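\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ent}{ent}

\title{Cull the clauses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sparsification lemma rewrites a $d$-CNF formula on $n$ variables as a disjunction of $2^{\eps n}$ formulas, each with at most $\Delta n$ clauses. Since 2006 the best known bound on the density $\Delta$ has been $(d/\eps)^{O(d)}$.

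We remove $d$ from the base of this bound and determine the exponent: there is an absolute constant $K$ such that $\Delta=(K\log(2/\eps)/\eps)^{d-1}$ suffices. From the same argument we obtain
\begin{itemize}
\item a lower bound $\Delta\ge (c/\eps)^{d-1}$, so that the optimal density is $2^{\Theta(d)}$ for every small fixed $\eps$; and
\item a hypergraph container theorem in which the size of the fingerprints grows logarithmically, rather than quadratically, with the rank.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$d$-CNF formula} is a conjunction of clauses with at most $d$ literals each. On $n$ variables it may have about $n^d$ clauses. The sparsification lemma of Impagliazzo, Paturi and Zane \cite{IPZ} brings this number down to $\Delta n$, at the price of splitting the formula into $2^{\eps n}$ cases. We call $\Delta$ the \emph{density} of the resulting formulas. In the original proof it is doubly exponential in $d$. Calabro, Impagliazzo and Paturi improved it as follows.

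\begin{theorem}[\cite{IPZ,CIP}]\label{th:old}
For every $d\ge2$ and $\eps\in(0,1]$, every $d$-CNF formula on $n$ variables is equivalent to a disjunction of at most $2^{\eps n}$ $d$-CNF formulas, each with at most $(O(d/\eps))^{3d}\,n$ clauses.
\end{theorem}

The lemma is a basic tool of exponential-time complexity; see the survey \cite{Ned}. It was designed to transfer hardness, but it transfers algorithms as well. After the recent announcements of subexponential algorithms for $d$-SAT, Kundu, Panolan, Saurabh, Xue and Zehavi \cite{KPSXZ} used a version of it for hitting sets to derive subexponential parameterized algorithms. Nothing in the present paper depends on those announcements.

The density has to grow exponentially with $d$; see \cite{MRW,SS} for limits on sparsification. For fixed $\eps$ this leaves a gap between $2^{\Omega(d)}$ and $2^{O(d\log d)}$, which to our knowledge has been open since \cite{CIP}. The purpose of this paper is to close it.

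A related gap appears for hypergraph containers, introduced by Balogh, Morris and Samotij \cite{BMS} and by Saxton and Thomason \cite{ST}. The dependence on the rank $d$ was made polynomial by Balogh and Samotij \cite{BS}. The best bound that we know, in the form that concerns us, is due to Campos and Samotij.

\begin{theorem}[\cite{CS}]\label{th:cs}
Let $\cH$ be a $d$-uniform hypergraph on $N$ vertices and let $0<p\le 1/(8d^2)$. There is a family of vertex sets $W$ of size at most $8d^2pN$, each with an associated set $C(W)$, such that:
\begin{enumerate}
\item every independent set $I$ of $\cH$ satisfies $W\subseteq I\subseteq C(W)$ for some $W$; and
\item for every $W$ there is a family $\cG(W)$ of subsets of $C(W)$ of size at least $2$, with $\sum_{T\in\cG(W)}p^{|T|}\le p|C(W)|$, such that every edge of $\cH$ inside $C(W)$ contains a member of $\cG(W)$.
\end{enumerate}
\end{theorem}

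The sets $W$ are called \emph{fingerprints} and the sets $C(W)$ \emph{containers}.

\subsection*{Our contribution}
Our main result is a sparsification lemma whose density is single-exponential in the width.

\begin{theorem}\label{th:main}
There is an absolute constant $K$ with the following property. For every $d\ge2$ and $\eps\in(0,1]$, every $d$-CNF formula $F$ on $n$ variables is equivalent to a disjunction of at most $2^{\eps n}$ $d$-CNF formulas, each with at most
\[
\left(\frac{K\log(2/\eps)}{\eps}\right)^{d-1} n
\]
clauses. Each of these clauses is contained in a clause of $F$. The formulas can be computed deterministically in time $2^{\eps n+d}(n+|F|)^{O(1)}$.
\end{theorem}

Except for the logarithm and the value of $K$, this cannot be improved. The lower bound holds even if the new clauses are unrelated to those of $F$ and running time is ignored.

\begin{theorem}\label{th:lower}
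There are absolute constants $c>\eps_0>0$ such that the following holds for all $d\ge2$, all $\eps\in(0,\eps_0]$ and all sufficiently large $n$. Some $d$-CNF formula on $n$ variables is not equivalent to any disjunction of at most $2^{\eps n}$ $d$-CNF formulas on the same variables with at most $(c/\eps)^{d-1}n$ clauses each.
\end{theorem}

So for every fixed $\eps\le\eps_0$ the optimal density is $2^{\Theta(d)}$, and for every fixed $d$ it is $(1/\eps)^{d-1+o(1)}$ as $\eps\to0$. Our method also replaces the factor $d^2$ of Theorem~\ref{th:cs} by $\log d$.

\begin{theorem}\label{th:containers}
There is an absolute constant $K$ such that, for every hypergraph of rank at most $d\ge2$ on $N$ vertices and every $p>0$, the conclusion of Theorem~\ref{th:cs} holds with fingerprints of size at most $KpN\log d$. Moreover, in item~(1) the set $W$ can be chosen so that $I$ contains no member of $\cG(W)$.
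\end{theorem}

We make no attempt to optimize the constants, which are large.

\subsection*{Our techniques}
An assignment satisfies a formula when its true literals hit every clause, so we work with hitting sets. Our branching resembles the \emph{virtual branching} used for $K_r$-\textsc{Cover} by Berthe, Bougeret, Gon\c{c}alves and Raymond \cite{BBGR}, who build on \cite{LPSXZ}. They choose a small clique, which we call a \emph{core}, and consider two cases. If the solution hits the core, then the core is stored as an \emph{annotation}, that is, as one more set that must be hit. Otherwise the solution has to hit the \emph{petals} of the core, which are the sets that complete it to a forbidden clique. Neither case decides which vertex is taken. Their analysis rests on two counts: there are few cores, and few petals have to be absorbed. The proof in \cite{IPZ} also branches on the core and the petals of a sunflower.

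In these works a core lies inside a single edge. We apply a similar branching to cores that are spread over the whole hypergraph and may contain a small constant fraction of its $N$ vertices. There are still only $2^{\eps n}$ such cores. We compute petals with respect to both the edges and the earlier annotations. The annotations serve only this purpose and need not be copied to the output. What remains is to find one core $W$ that has a small family of petals such that every edge contains one of them.

We choose $W$ at random from the hard-core distribution on the independent sets, a distribution that Campos and Samotij \cite{CS} used to build containers. We then consider the minimal sets of the form $T=E\setminus W$, where $E$ is an edge. Such \emph{fragments} are counted by the encoding argument of Alweiss, Lovett, Wu and Zhang \cite{ALWZ} and of Park and Pham \cite{PP}: move $T$ into $W$, and recover it as a subset of a canonical edge in $W\cup T$. A similar argument gives the DNF compression of \cite{LWZ}.

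In our setting $W\cup T$ is not independent, so part of $T$ has to be left out and encoded by other means. Leaving out one vertex costs a factor $N$, which is what we want. If that does not suffice, then $T$ can be shortened by one vertex and we may start again. But this can happen $d$ times, and sharing the budget among $d$ rounds brings back a factor $d^d$.

The new step is to leave out a large part of $T$ and to encode this part \emph{recursively}. We sample the core in stages, and place a complete run of the construction for rank about $2d/3$ between two ordinary rounds. This run supplies a short list of candidates for the part that is left out. The rest of $T$ is moved into the two surrounding rounds. Any fragment that resists this treatment contains a petal of size about $2d/3$. The rank thus drops geometrically, and all losses multiply to $2^{O(d)}$.

\subsection*{Organization of the paper}
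Section~\ref{sec:prelim} fixes the notation. The random core is defined in Section~\ref{sec:grow} and its petals are counted in Section~\ref{sec:count}. Section~\ref{sec:cull} contains the branching and the proof of Theorem~\ref{th:main}. Theorems~\ref{th:lower} and~\ref{th:containers} are proved in Section~\ref{sec:apps}, and Section~\ref{sec:open} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Counting}
Logarithms are binary. We write $\ent$ for the binary entropy function. For $0<x\le1/2$ we have $\ent(x)\le x\log(e/x)$, and an $N$-element set has at most $2^{\ent(x)N}$ subsets of size at most $xN$.

\subsection*{Hypergraphs}
Throughout, $V$ is a set of $N\ge1$ vertices. A \emph{hypergraph} on $V$ is a family of nonempty subsets of $V$, called \emph{edges}. Its \emph{rank} is the largest size of an edge. A set $I\subseteq V$ is \emph{independent} if it contains no edge, that is, if $V\setminus I$ is a hitting set. The family of independent sets of $\cH$ is denoted by $\cI(\cH)$.

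We say that $\cG$ \emph{refines} $\cH$ if every edge of $\cH$ contains an edge of $\cG$. In that case $\cI(\cG)\subseteq\cI(\cH)$. For $p>0$ the \emph{$p$-weight} of $\cG$ is
\[
w_p(\cG)=\sum_{T\in\cG}p^{|T|-1}.
\]
If $\cG$ has rank at most $d$ and $p\le1$, then $|\cG|\le p^{1-d}w_p(\cG)$.

\subsection*{Complexes and petals}
A \emph{complex} on $V$ is a nonempty family $\cD$ of subsets of $V$ that is closed under taking subsets. Its members are its \emph{faces}. A \emph{petal} of a face $W$ is a set $T\subseteq V$ such that $W\cup T\notin\cD$. We use the following facts without further mention. Petals are nonempty. A superset of a petal is a petal. If $T$ is a petal of $W$, then so is $T\setminus W$, and $T$ is a petal of every face that contains $W$.

\section{Growing a core}\label{sec:grow}

Fix a complex $\cD$. For a face $W$, call a set $X\subseteq V\setminus W$ \emph{admissible} if $W\cup X\in\cD$. For $q>0$ let
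\[
Z_q(W)=\sum_{X\text{ admissible for }W}q^{|X|}.
\]
A \emph{round of activity $q$} from $W$ picks an admissible set $X$ with probability $q^{|X|}/Z_q(W)$ and moves to the face $W\cup X$.

A \emph{schedule} is a finite, possibly empty, sequence $\sigma=(q_1,\dots,q_s)$ of positive numbers. Its \emph{total activity} is $\|\sigma\|=q_1+\dots+q_s$. A \emph{run} of $\sigma$ from a face $W_0$ is a sequence $\rho=(X_1,\dots,X_s)$ of pairwise disjoint subsets of $V\setminus W_0$ such that $W_0\cup X_1\cup\dots\cup X_s$ is a face. This face is the \emph{end} of the run. Performing rounds of activities $q_1,\dots,q_s$ one after another produces the run $\rho$ with probability
\begin{equation}\label{eq:prob}
\Pr(\rho)=\prod_{i=1}^s\frac{q_i^{|X_i|}}{Z_{q_i}(W_0\cup X_1\cup\dots\cup X_{i-1})}.
\end{equation}
Random runs always have this distribution. We need two properties of it. The first says that the core stays small.

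\begin{lemma}\label{lem:small}
Let $W$ be the end of a random run of $\sigma$ from $W_0$. For every nonempty $S\subseteq V\setminus W_0$ we have $\Pr(S\subseteq W)\le\|\sigma\|^{|S|}$. In particular $\E|W\setminus W_0|\le\|\sigma\|N$.
\end{lemma}

\begin{proof}
In one round of activity $q$, the map $X\mapsto X\setminus S'$ sends the admissible sets that contain a given set $S'$ injectively to admissible sets. Hence $S'$ is contained in the chosen set with probability at most $q^{|S'|}$. Now fix a partition $(S_1,\dots,S_s)$ of $S$, with empty parts allowed. Conditioning round by round, the probability that $S_i\subseteq X_i$ for every $i$ is at most $\prod_iq_i^{|S_i|}$. The sum of these products over all partitions is $\|\sigma\|^{|S|}$.
\end{proof}

The second says that we may plant vertices in a run and pay only their activities.

\begin{lemma}\label{lem:plant}
Let $\rho=(X_1,\dots,X_s)$ and $\hat\rho=(\hat X_1,\dots,\hat X_s)$ be runs of $\sigma$ from the same face, and suppose that $X_i\subseteq\hat X_i$ for every $i<s$. Then
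\[
\Pr(\hat\rho)\ge\Pr(\rho)\prod_{i=1}^sq_i^{|\hat X_i|-|X_i|}.
\]
\end{lemma}

\begin{proof}
If $W\subseteq W'$ are faces, then every set that is admissible for $W'$ is admissible for $W$, so $Z_q(W')\le Z_q(W)$. Therefore each denominator in \eqref{eq:prob} for $\hat\rho$ is at most the corresponding denominator for $\rho$.
\end{proof}

Note that Lemma~\ref{lem:plant} allows vertices to be removed from the last round.

\section{Counting petals}\label{sec:count}

The next lemma is the heart of the paper. Its bound holds for every complex, however large its minimal non-faces are. This is what will allow us to use large annotations.

\begin{lemma}[counting petals]\label{lem:count}
For every integer $m\ge1$ and every $p>0$ there is a schedule $\sigma(m,p)$ of total activity at most $p$ with the following property. Let $\cD$ be a complex on $V$ and let $W_0$ be a face. To every run $\rho$ of $\sigma(m,p)$ from $W_0$, with end $W$, one can associate a hypergraph $\cG(W_0,\rho)$ such that:
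\begin{enumerate}
\item\label{i:petal} every edge of $\cG(W_0,\rho)$ is a petal of $W$, is disjoint from $W$, and has at most $m$ vertices;
\item\label{i:refine} every petal of $W_0$ with at most $m$ vertices contains an edge of $\cG(W_0,\rho)$; and
\item\label{i:weight} for a random run $\rho$, we have $\E\,w_p(\cG(W_0,\rho))\le10^{4m}N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=1$ we take the empty schedule and let $\cG(W_0,\rho)$ consist of the one-vertex petals of $W_0$. Its $p$-weight is at most $N$.

Let $m\ge2$ and set
\[
h=\left\lfloor\frac{2m+1}{3}\right\rfloor,\qquad a=m-h,\qquad q=\frac p4.
\]
We have $1\le h\le3m/4$, which is immediate for $m\ge4$ and is checked directly for $m=2,3$. In particular $a\ge1$. Since $3h\ge2m-1$, we also have
\begin{equation}\label{eq:a}
a\le 2a-1\le h.
\end{equation}
We write $\cG'(\cdot,\cdot)$ for the hypergraphs given by the induction hypothesis for the parameters $(h,q)$ and the complex $\cD$. They are fixed once and for all, for every starting face.

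The schedule $\sigma(m,p)$ is the concatenation of four parts:
\[
(q),\qquad\sigma(h,q),\qquad(q),\qquad\sigma(h,q).
\]
Its total activity is at most $4q=p$, and it depends on neither $\cD$ nor $W_0$. We write a run as $(X,\tau,X',\tau')$, where $X$ and $X'$ are the sets chosen in the two single rounds. The faces reached after the four parts are denoted by $W_1,W_2,W_3,W_4$. Thus $W_1=W_0\cup X$ and $W_3=W_2\cup X'$. We call $(X,\tau,X')$ the \emph{prefix} of the run.

Call a set \emph{old} if it is a petal of $W_0$ with at most $m$ vertices. A \emph{fragment} is an inclusion-minimal member of the family $\{E\setminus W_3: E\text{ is old}\}$. Every fragment is a petal of $W_3$. A fragment is \emph{tough} if it contains no petal of $W_3$ with at most $h$ vertices. Let $\cR$ be the family of tough fragments, which depends only on the prefix. We associate to the run the hypergraph
\[
\cG=\{T\setminus W_4:T\in\cR\}\ \cup\ \cG'(W_3,\tau').
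\]

Item~(\ref{i:petal}) is clear. For item~(\ref{i:refine}), note that an old set contains some fragment $T$. If $T$ is tough, then it contains the edge $T\setminus W_4$. Otherwise $T$ contains a petal of $W_3$ with at most $h$ vertices, and this petal contains an edge of $\cG'(W_3,\tau')$.

To prove item~(\ref{i:weight}) we encode the tough fragments. Consider a prefix $(X,\tau,X')$ and a set $T\in\cR$. Toughness means that
\begin{equation}\label{eq:tough}
W_3\cup S\in\cD\quad\text{for every }S\subseteq T\text{ with }|S|\le h.
\end{equation}
In particular $|T|>h$. Choose an old set $E$ with $E\setminus W_3=T$, and choose $A\subseteq T$ with $|A|=a$. By \eqref{eq:a} and \eqref{eq:tough}, $W_3\cup A$ is a face. As $A$ is disjoint from $W_3$, it follows that $\tau$ is also a run of $\sigma(h,q)$ from $W_1\cup A$. Its end is then $W_2\cup A$.

The set $E\setminus A$ is a petal of $W_1\cup A$ with at most $m-a=h$ vertices. By the induction hypothesis we may choose
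\[
Y\in\cG'(W_1\cup A,\tau)\quad\text{with}\quad Y\subseteq E\setminus A.
\]
The set $Y$ is a petal of $W_2\cup A$ and is disjoint from it. Since $E\setminus W_2\subseteq X'\cup T$, we have $Y\subseteq(X'\cup T)\setminus A$. Define
\[
\hat X=X\cup A,\qquad\hat X'=(X'\cup T)\setminus(A\cup Y).
\]
We call $(\hat X,\tau,\hat X',Y)$ the \emph{code} of $(X,\tau,X',T)$.

\begin{claim}\label{cl:valid}
The triple $(\hat X,\tau,\hat X')$ is a prefix, its end is $(W_3\cup T)\setminus Y$, and
\[
\Pr(X,\tau,X')\,q^{|T|-1}\le\Pr(\hat X,\tau,\hat X')\,q^{|Y|-1}.
\]
\end{claim}

\begin{proof}
The non-face $W_2\cup A\cup Y$ is contained in $W_3\cup A\cup(Y\cap T)$. So \eqref{eq:tough} gives $a+|Y\cap T|\ge h+1$. Using \eqref{eq:a} we get
\[
|T\setminus Y|\le m-(h+1-a)=2a-1\le h.
\]
By \eqref{eq:tough} again, $W_3\cup(T\setminus Y)$ is a face, and hence so is its subset $(W_3\cup T)\setminus Y$. The sets $W_0$, $\hat X$, those of $\tau$, and $\hat X'$ are pairwise disjoint, and their union is $(W_3\cup T)\setminus Y$. This proves the first two assertions.

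The two prefixes differ only in their first and last rounds, both of activity $q$. We have $X\subseteq\hat X$ and
\[
|\hat X|+|\hat X'|=|X|+|X'|+|T|-|Y|.
\]
The inequality now follows from Lemma~\ref{lem:plant}.
\end{proof}

\begin{claim}\label{cl:decode}
At most $2^m$ quadruples $(X,\tau,X',T)$ have the same code.
\end{claim}

\begin{proof}
Fix a code, and let $\Omega$ be the union of $Y$ and the end of $(\hat X,\tau,\hat X')$. For every quadruple with this code we have $\Omega=W_3\cup T$. So $\Omega$ contains an old set, and we fix one such set $E^*$, depending only on the code.

For every quadruple with this code, $E^*\setminus W_3\subseteq T$. By the minimality of fragments, $E^*\setminus W_3=T$. Thus $T$ is one of the at most $2^m$ subsets of $E^*$. Finally, the code and $T$ determine the quadruple, because $X=\hat X\setminus T$ and $X'=(\hat X'\cup Y)\setminus T$.
\end{proof}

Every code consists of a prefix $(\hat X,\tau,\hat X')$ and an edge $Y$ of $\cG'(W_0\cup\hat X,\tau)$. Summing the inequality of Claim~\ref{cl:valid} over all quadruples and applying Claim~\ref{cl:decode}, we obtain
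\begin{align*}
\E\,w_q(\cR)
&\le2^m\sum_{(\hat X,\tau,\hat X')}\Pr(\hat X,\tau,\hat X')\;w_q\bigl(\cG'(W_0\cup\hat X,\tau)\bigr)\\
&=2^m\,\E\,w_q\bigl(\cG'(W_1,\tau)\bigr)\ \le\ 2^m\,10^{4h}N.
\end{align*}
The last step is the induction hypothesis, applied conditionally on $W_1$.

It remains to account for the fourth part of the run. Condition on the prefix and let $T\in\cR$. Summing over the possible values $S$ of $T\cap W_4$ and using Lemma~\ref{lem:small}, we have
\[
\E\,p^{|T\setminus W_4|-1}\le\sum_{S\subseteq T}q^{|S|}p^{|T|-|S|-1}=\frac{(p+q)^{|T|}}{p}\le\frac{5^m}{4}\,q^{|T|-1}.
\]
Moreover $w_p(\cG'(W_3,\tau'))\le4^{h-1}w_q(\cG'(W_3,\tau'))$, and the induction hypothesis applies conditionally on $W_3$. Altogether,
\[
\E\,w_p(\cG)\le\left(\frac{10^m}{4}+4^{h-1}\right)10^{4h}N\le10^m\cdot10^{3m}N,
\]
where we used $h\le3m/4$. This is item~(\ref{i:weight}).
\end{proof}

From now on we only need one good outcome of this random process.

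\begin{corollary}\label{cor:core}
Let $\cD$ be a complex on $V$, let $W_0$ be a face, and let $m\ge1$ and $p>0$. There are a face $W\supseteq W_0$ and a hypergraph $\cG$ of rank at most $m$, consisting of petals of $W$, such that
\[
|W\setminus W_0|\le2pN,\qquad w_p(\cG)\le2\cdot10^{4m}N,
\]
and every petal of $W_0$ with at most $m$ vertices contains an edge of $\cG$.
\end{corollary}

\begin{proof}
By Lemmas~\ref{lem:small} and~\ref{lem:count}, for a random run of $\sigma(m,p)$ the quantity
\[
\frac{|W\setminus W_0|}{pN}+\frac{w_p(\cG(W_0,\rho))}{10^{4m}N}
\]
has expectation at most $2$. Take a run for which it is at most $2$.
\end{proof}

\section{Cull the clauses}\label{sec:cull}

We now describe the virtual branching. It takes a hypergraph $\cH$ and a size bound $s$. Start with $\cD_1=\cI(\cH)$, and repeat the following for $i=1,2,\dots$ as long as $\cD_i$ is nonempty.
\begin{enumerate}
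\item Choose a face $W_i$ of $\cD_i$ with $|W_i|\le s$. This is the core. The rule for choosing it will depend on the application.
\item In the first branch, the hitting set avoids $W_i$ and must therefore hit all petals of $W_i$ in $\cD_i$. This branch is a leaf.
\item In the second branch, the hitting set meets $W_i$. Record $W_i$ as an annotation by setting $\cD_{i+1}=\{I\in\cD_i:W_i\not\subseteq I\}$, and continue.
\end{enumerate}
Each nonempty $\cD_i$ is a complex. It consists of the sets that contain no edge of $\cH$ and none of $W_1,\dots,W_{i-1}$. In particular, the edges of $\cH$ are petals of all its faces.

\begin{lemma}\label{lem:branch}
The cores $W_i$ are pairwise distinct, so the branching stops. For every $I\in\cI(\cH)$ there is an index $i$ such that $W_i\subseteq I$ and $I\in\cD_i$. For this index, $I$ contains no petal of $W_i$ in $\cD_i$.
\end{lemma}

\begin{proof}
The set $W_i$ belongs to $\cD_i$ and to no later family, which proves the first assertion. The last family is empty, so there is an $i$ with $I\in\cD_i\setminus\cD_{i+1}$. Then $W_i\subseteq I$. For every $T\subseteq I$, the set $W_i\cup T$ is contained in the face $I$, so $T$ is not a petal of $W_i$.
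\end{proof}

This gives the sparsification lemma for hypergraphs.

\begin{theorem}\label{th:hyper}
Let $\cH$ be a hypergraph of rank at most $d$ on $V$, let $0<p\le1/4$, and put $\Lambda=2^{\ent(2p)N}$. There are hypergraphs $\cG_1,\dots,\cG_t$ of rank at most $d$, with $t\le\Lambda$, such that each of them refines $\cH$ and
\[
\cI(\cH)=\cI(\cG_1)\cup\dots\cup\cI(\cG_t).
\]
They can be chosen to satisfy either of the following.
\begin{enumerate}
\item\label{i:exist} For every $i$ we have $w_p(\cG_i)\le2\cdot10^{4d}N$.
\item\label{i:algo} For every $i$ we have $|\cG_i|\le2^{d+1}10^{4d}p^{1-d}N$, and every edge of $\cG_i$ is a subset of an edge of $\cH$. This list can be computed in time $\Lambda^3\,2^d(N+|\cH|)^{O(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Run the branching with $s=2pN$. There are at most $\Lambda$ possible cores, hence at most $\Lambda$ steps. At step $i$ we will output a hypergraph $\cG_i$ that refines $\cH$ and consists of petals of $W_i$ in $\cD_i$. Then $\cI(\cG_i)\subseteq\cI(\cH)$ for every $i$, and Lemma~\ref{lem:branch} shows that every independent set of $\cH$ belongs to some $\cI(\cG_i)$.

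For item~(\ref{i:exist}), let $W_i$ and $\cG_i$ be given by Corollary~\ref{cor:core}, applied to $\cD_i$ with $W_0=\emptyset$ and $m=d$.

For item~(\ref{i:algo}) we try every face $W$ of $\cD_i$ with $|W|\le2pN$. Say that two edges of $\cH$ \emph{conflict} if their intersection is a petal of $W$. Greedily compute a maximal family $\cP_W\subseteq\cH$ of pairwise non-conflicting edges. Let $\cG_W$ consist of all petals of $W$ that are contained in an edge of $\cP_W$. Every edge of $\cH$ belongs to $\cP_W$ or conflicts with one of its members, so $\cG_W$ refines $\cH$. We choose for $W_i$ a face that minimizes $|\cG_W|$, and set $\cG_i=\cG_{W_i}$.

To bound $|\cG_i|$, let $W$ and $\cG$ be the face and the hypergraph given by Corollary~\ref{cor:core}. Every edge of $\cP_W$ contains an edge of $\cG$. No two of them contain the same one, since they would then conflict. Hence
\[
|\cG_i|\le|\cG_W|\le2^d|\cP_W|\le2^d|\cG|\le2^{d+1}10^{4d}p^{1-d}N.
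\]

Membership in $\cD_i$ is tested against $\cH$ and the stored annotations, in time $\Lambda(N+|\cH|)^{O(1)}$. Each candidate $W$ requires $O(1+|\cH|^2+2^d|\cH|)$ such tests. There are at most $\Lambda$ candidates in each of the at most $\Lambda$ steps, which gives the running time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $F$ has an empty clause, we output the empty disjunction. Otherwise let $V$ be the set of the $N=2n$ literals, and view the clauses of $F$ as the edges of a hypergraph $\cH$ on $V$. Conversely, every hypergraph on $V$ can be read as a CNF formula. An assignment satisfies such a formula if and only if its set of false literals is independent.

Let $\ell=\log(2/\eps)\ge1$ and $p=\eps/(200\ell)$. Then
\[
\ent(2p)\le\frac{\eps}{100\ell}\bigl(\log(50e)+\log\ell+\ell\bigr)\le\frac{\eps}{10},
\]
so $\Lambda^3\le2^{\eps n}$. By item~(\ref{i:algo}) of Theorem~\ref{th:hyper} we compute, within the required time, at most $2^{\eps n}$ formulas whose disjunction is equivalent to $F$. Each has at most $4(2\cdot10^4)^dp^{1-d}n$ clauses. Since $d\le2(d-1)$, this is at most $(K\ell/\eps)^{d-1}n$ for an absolute constant $K$.
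\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Bounded occurrences}
The sparsification lemma is often used with a bound on the number of occurrences of each variable. This costs one more factor.

\begin{corollary}
There is an absolute constant $K$ such that, for $d\ge2$ and $\eps\in(0,1]$, every $d$-CNF formula on $n$ variables is equivalent to a disjunction of at most $2^{\eps n}$ $d$-CNF formulas in which every variable occurs in at most $(K\log(2/\eps)/\eps)^d$ clauses.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} with $\eps/2$, and let $\Delta$ be the resulting bound on the density. In each formula, at most $\eps n/2$ variables occur in more than $2d\Delta/\eps$ clauses. Try all values of these variables, substitute them, and record them by unit clauses. Discard a branch if it creates an empty clause. The bound $2d\Delta/\eps$ has the required form.
\end{proof}

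\subsection{The lower bound}
We prove Theorem~\ref{th:lower} with $\eps_0=1/20000$ and $c=1/8000$. The hard formula is random. Theorem~\ref{th:hyper} is used to describe the short formulas that could imply it.

Fix $d$ and $\eps\le\eps_0$, and let $n$ be large. In this subsection $V$ is the set of the $n$ variables, and an assignment is identified with its set of false variables. Let $q=20\eps\le10^{-3}$, and let $\mu$ be the distribution in which each variable is false independently with probability $q$. Call a formula $G$ \emph{heavy} if its satisfying assignments have $\mu$-measure at least $e^{-3qn/20}$. Let $\cH_G$ be the family of the $d$-subsets of $V$ that are contained in no satisfying assignment of $G$.

\begin{lemma}\label{lem:heavy}
For every heavy formula $G$ there is a set $U_G\subseteq V$ with $|U_G|\ge3n/4$ that contains only $O_d(n^{d-1}\log n)$ edges of $\cH_G$.
\end{lemma}

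\begin{proof}
Apply item~(\ref{i:exist}) of Theorem~\ref{th:hyper} to $\cH_G$ with $p=1/\log n$. It gives $2^{o(n)}$ hypergraphs. All satisfying assignments of $G$ are independent in $\cH_G$, so one of these hypergraphs, say $\cG$, satisfies $\mu(\cI(\cG))\ge e^{-qn/4}$.

If $\cG$ has $s$ one-vertex edges, then $\mu(\cI(\cG))\le(1-q)^s\le e^{-qs}$. Hence $s\le n/4$. Let $U_G$ be $V$ without these $s$ vertices. An edge of $\cH_G$ inside $U_G$ contains an edge of $\cG$ of size at least $2$. As $pn\ge1$, the number of such edges of $\cH_G$ is at most
\[
\sum_{T\in\cG,\ |T|\ge2}n^{d-|T|}\le\frac{n^{d-1}}{pn}\,w_p(\cG)=O_d(n^{d-1}\log n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Put
\[
m=\left\lfloor\frac{q^{1-d}n}{20}\right\rfloor,\qquad r=\left(\frac23\right)^{d}\frac m2,\qquad M=\left\lfloor\frac r{2d}\right\rfloor.
\]
Since $q\le10^{-3}$, we have $r\ge4n$. Since $(2/3)^d/(80d)>400^{1-d}$, we have $M\ge(c/\eps)^{d-1}n$ for large $n$.

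Choose $m$ subsets of $V$ of size $d$, independently and uniformly. Let $F$ be the formula that has these sets as clauses, with all literals positive. Clauses are counted with multiplicity. We claim that both of the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] Every $U\subseteq V$ with $|U|\ge3n/4$ contains at least $r$ clauses of $F$.
\item[(b)] For every heavy $d$-CNF formula $G$ with at most $M$ clauses, fewer than $r$ clauses of $F$ are edges of $\cH_G$ inside $U_G$.
\end{enumerate}
For (a), a random clause lies in a given $U$ with probability at least $(2/3)^d$. The expected number of such clauses is thus at least $2r$. By the Chernoff bound there are fewer than $r$ with probability at most $e^{-r/4}\le e^{-n}$, and there are at most $2^n$ sets $U$.

For (b), fix $G$. By Lemma~\ref{lem:heavy}, a random clause is an edge of $\cH_G$ inside $U_G$ with probability at most some $\beta=O_d(\log n/n)$. So at least $r$ clauses are of this kind with probability at most $2^m\beta^r$. There are at most $(3n)^{dM}\le(3n)^{r/2}$ formulas $G$. As $m=O_d(r)$, property (b) fails with probability at most $(O_d(\log n/\sqrt n))^r=o(1)$.

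Fix a formula $F$ that satisfies (a) and (b). Its clauses define decreasing events, so by Harris's inequality its satisfying assignments have measure at least
\[
(1-q^d)^m\ge e^{-2q^dm}\ge e^{-qn/10}.
\]
Suppose that $F$ is equivalent to a disjunction of at most $2^{\eps n}\le e^{qn/20}$ $d$-CNF formulas with at most $M$ clauses each. One of them, $G$, is then heavy. Since $G$ implies $F$, every clause of $F$ is an edge of $\cH_G$. By (a), at least $r$ of these clauses lie inside $U_G$, contradicting~(b).
\end{proof}

\subsection{Containers}
In Corollary~\ref{cor:core}, the factor $10^{4m}$ can be absorbed into $p$ for the edges with more than $m/2$ vertices. Repeating this once for each scale gives the next lemma. Let $L=10^{15}$.

\begin{lemma}\label{lem:scales}
Let $\cD$ be a complex on $V$, let $W_0$ be a face, and let $d\ge2$ and $p>0$. There are a face $W\supseteq W_0$ with $|W\setminus W_0|\le2LpN\log d$ and a family $\cG$ of petals of $W$, each of size at least $2$, such that:
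\begin{enumerate}
\item $w_p(\cG)\le N/2$; and
\item every petal of $W_0$ with at most $d$ vertices contains a member of $\cG$ or a one-vertex petal of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $m=d$ and the face $W_0$. While $m\ge2$, apply Corollary~\ref{cor:core} to the current face with parameters $m$ and $Lp$. Move to the face that it provides, add to $\cG$ the provided edges that have more than $m/2$ vertices, and replace $m$ by $\lfloor m/2\rfloor$.

There are at most $\log d$ stages, and each adds at most $2LpN$ vertices to the face. The edges not added to $\cG$ at one stage are petals of the new face with at most $\lfloor m/2\rfloor$ vertices. They are therefore refined at the next stage, or are singletons if there is no next stage. This proves item~(2).

An edge $T$ added at the stage with value $m$ satisfies $|T|-1\ge\lfloor m/2\rfloor\ge m/3$. The edges added at this stage thus have $p$-weight at most $L^{-m/3}\cdot2\cdot10^{4m}N=2\cdot10^{-m}N$. The sum of these bounds over all $m\ge2$ is less than $N/2$.
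\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:containers}]
We run the branching of Section~\ref{sec:cull} with $s=4LpN\log d$. We describe how the core is chosen at step $i$. For a face $W$ of $\cD_i$ let
\[
C_W=\{v\in V:W\cup\{v\}\in\cD_i\}.
\]
This set contains $W$, and it can only shrink when $W$ grows.

Start with $W=\emptyset$. If $C_W$ is empty, stop with $W_i=W$ and $\cG=\emptyset$. Otherwise apply Lemma~\ref{lem:scales} on the vertex set $C_W$, to the complex of the faces of $\cD_i$ contained in $C_W$, with starting face $W$. We obtain a face $W'$ and a family $\cG$. If $|C_{W'}|\ge|C_W|/2$, stop with $W_i=W'$. Otherwise repeat with $W'$ in place of $W$. The vertex set is at least halved between consecutive applications, so $|W_i|\le s$.

Let $C(W_i)=C_{W_i}$, and let $\cG(W_i)$ consist of the members of the last family $\cG$ that are contained in $C(W_i)$. This is well defined because the cores are distinct. The stopping rule gives $w_p(\cG(W_i))\le|C(W_i)|$, which is the required weight bound. An edge of $\cH$ inside $C(W_i)$ contains no one-vertex petal of $W_i$, so it contains a member of $\cG(W_i)$.

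Finally, let $I$ be independent and let $i$ be given by Lemma~\ref{lem:branch}. Then $W_i\subseteq I$ and $I$ contains no petal of $W_i$. Hence $I\subseteq C(W_i)$, and $I$ contains no member of $\cG(W_i)$.
\end{proof}

\section{Open problems}\label{sec:open}

Theorems~\ref{th:main} and~\ref{th:lower} determine the growth of the optimal density with $d$ and the exponent of $1/\eps$. They still differ by a factor $(O(\log(2/\eps)))^{d-1}$. The logarithm comes from counting the possible cores, and we do not know how much of it is needed.

The algorithm of \cite{IPZ} lists its formulas in polynomial space. Ours stores all annotations, of which there may be $2^{\Theta(\eps n)}$. Can the density of Theorem~\ref{th:main} be reached in polynomial space?

In \cite{BBGR,KPSXZ} the branching is measured against the size $k$ of the solution, which may be much smaller than the number of vertices. Our proof does not give such a statement, since it counts cores among all vertices. Can every instance of $d$-\textsc{Hitting Set} be split into $2^{\eps k}$ instances with $(2/\eps)^{O(d)}k$ sets each?

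\end{document}
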